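\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\CC}{\mathbf C}
\newcommand{\FF}{\mathbf F}
\newcommand{\Qb}{\overline{\mathbf Q}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\VV}{\mathbf V}
\newcommand{\bz}{\mathbf z}
\newcommand{\ba}{\mathbf a}
\newcommand{\dR}{H^1_{\mathrm{dR}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title[Magnetic modular forms and $p$-adic periods]{Magnetic modular forms and transcendence of $p$-adic periods via Hecke orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
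\keywords{Crystalline Frobenius, $p$-adic Eisenstein series, $p$-adic Gamma function, Hecke orbits, magnetic modular forms}
\subjclass{11J89, 11F33, 11G07, 11S80, 14F30}

\begin{abstract}
In this paper we prove a transcendence theorem for an elliptic curve over $\Qb$ at a single prime of good reduction: a non-scalar endomorphism of the special fiber has an eigenline defined over $\Qb$ in de Rham cohomology only if it lifts up to isogeny. Hence Katz's $p$-adic Eisenstein series $E_2$ is transcendental at every ordinary curve without complex multiplication, and Morita's values $\Gamma_p(1/4)$ for $p\equiv 3 \bmod 4$ and $\Gamma_p(1/3)$ for $p\equiv 2\bmod 3$ are transcendental. We also deduce that, up to Bol derivatives, a magnetic modular form has its poles at CM points, as conjectured by B\"onisch, Duhr and Maggio.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}

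\subsection{Introduction}
In this paper we show that the Frobenius matrix of an elliptic curve at a prime of good reduction is transcendental unless complex multiplication (CM) forces it to be algebraic. We apply this to the $p$-adic Gamma function and to the Fourier coefficients of meromorphic modular forms. The entries of such matrices are $p$-adic periods of the kind studied by Ogus \cite{Ogus} and Andr\'e \cite{Andre03}. Ancona and Fr\u{a}\c{t}il\u{a} \cite{AF} have formulated an analogue of Grothendieck's period conjecture for them.

Over $\CC$, the corresponding results are due to Schneider \cite{Schneider} for elliptic periods and quasi-periods, and to Chudnovsky \cite{Chud} for $\Gamma(1/4)$ and $\Gamma(1/3)$. Their $p$-adic analogues are known for Tate curves, by the work of Bertrand \cite{Bertrand}, Barr\'e-Sirieix, Diaz, Gramain and Philibert \cite{BDGP}, and Nesterenko \cite{Nest}. Those proofs rest on the uniformization of the curve or on $q$-expansions, and neither is available at a prime of good reduction. For good reduction, the algebraization theorem of Bost \cite{Bost} gives information when almost all primes are taken together; see \cite[\S7.4]{Andre04}. As far as we know, the problem at a single prime has remained open, and no value of $\Gamma_p$ at a rational number was known to be transcendental.

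We work instead on the deformation disc of the special fiber. An eigenline of Frobenius spreads out to an integral curve of Ramanujan's differential equations over this disc. If one non-CM point of the integral curve is algebraic, then so are the points obtained from it by lifting endomorphisms of the special fiber to isogenies. We construct a quasimodular form vanishing to high order at these points, in the manner of Schneider and Lang. Isogenous points are used for transcendence in \cite{BDGP}, and Ramanujan's equations in \cite{Nest}. Charles \cite{Charles} compares the height of a Hecke orbit with its $p$-adic distribution.

Two further ideas are needed, because the degrees of these algebraic points grow too fast for the usual argument.
\begin{itemize}
\item[1.] We use all isogenous curves of a given level at once. They lie in many residue discs. The product formula then bounds the norm of a matrix that records which curves share a disc.
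\item[2.] We bound this norm from below by taking the level $L$ to be a product of many split primes. The test vector is of the type used for GCD sums by G\'al \cite{Gal} and Dyer--Harman \cite{DH}. The resulting lower bound exceeds every power of $\log L$, whereas the upper bound is $O(\log L)$.
\end{itemize}

\subsection{Main results}
Fix a prime $p$ and an embedding $\Qb\subset\CC_p$. Let $E/\Qb$ be an elliptic curve with good reduction $\bar E/\bar\FF_p$, and put $W=W(\bar\FF_p)$. Through the isomorphism of Berthelot and Ogus \cite{BO},
\begin{equation}\label{eq:BO}
H^1_{\mathrm{cris}}(\bar E/W)\otimes_W\CC_p\cong \dR(E/\Qb)\otimes_{\Qb}\CC_p,
\end{equation}
each $\alpha\in\mathrm{End}(\bar E)$ induces a linear operator $\alpha^*$ on the right-hand side. If $\alpha\notin\ZZ$, then $\alpha^*$ has two distinct eigenvalues. The reduction may be ordinary or supersingular.

\begin{theorem}\label{thm:main}
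For $\alpha\in\mathrm{End}(\bar E)\setminus\ZZ$, the following are equivalent.
\begin{enumerate}
\item An eigenline of $\alpha^*$ contains a nonzero vector of $\dR(E/\Qb)$.
\item A nonzero integer multiple of $\alpha$ lifts to an endomorphism of $E$.
\end{enumerate}
\end{theorem}

When $\bar E$ is ordinary, the position of the unit root line is measured by the value $E_2(E,\omega)$ of the $p$-adic Eisenstein series of weight two \cite[Appendix 2]{Katz73}.

\begin{cor}\label{cor:E2}
\begin{enumerate}
\item Suppose $\bar E$ is ordinary, and let $\omega$ be a nonzero invariant differential on $E$ over $\Qb$. Then $E_2(E,\omega)$ is algebraic if and only if $E$ has CM.
\item Let $E/\QQ$ have good reduction at $p$. Unless $E$ has CM and is ordinary at $p$, the matrix of Frobenius in any basis of $\dR(E/\QQ)$ has a transcendental entry.
\end{enumerate}
\end{cor}

For example, $y^2+y=x^3-x$ is ordinary at $5$ and has no CM. So the $5$-adic number $E_2(E,\omega)$ which enters its canonical $5$-adic height (see \cite{MST}) is transcendental.

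Applied to CM curves at supersingular primes, the theorem gives values of Morita's Gamma function.

\begin{theorem}\label{thm:gamma}
Let $N\in\{3,4\}$ and $p\equiv-1\bmod N$. Then $\Gamma_p(1/N)$ is transcendental.
\end{theorem}

For $p\equiv1\bmod N$ this number is algebraic, by Gross and Koblitz \cite{GK}.

Our last result concerns a meromorphic modular form $f=\sum a_nq^{n/N}$ of weight $k\ge2$ on $\Gamma(N)$. Given $d\ge1$, we call $f$ \emph{magnetic of depth $d$} if there is an integer $M\ge1$ such that
\[
a_n\in n^d\,\overline\ZZ[1/M]\qquad\text{for all }n.
\]
The first example was found by Broadhurst and Zudilin \cite{BZ} and proved by Li and Neururer \cite{LN}. Pa\c{s}ol and Zudilin \cite{PZ} gave examples of level one, such as $\Delta/E_4^2$. B\"onisch, Duhr and Maggio \cite{BDM} conjectured that magnetic forms have their poles at CM points and are preserved by the standard operators on modular forms. They proved this under a stronger $p$-adic hypothesis.

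The conjecture on poles has to be read modulo Bol derivatives. Indeed, $(q\,d/dq)^{k-1}h$ is magnetic for every meromorphic form $h$ of weight $2-k$ with algebraic coefficients, wherever its poles are.

\begin{theorem}\label{thm:magnetic}
Let $f$ be magnetic of weight $k\ge2$ and depth $d\ge 1$.
\begin{enumerate}
\item If $\tau_0$ is a point of the upper half plane which is not a CM point, then
\[
\Res_{\tau=\tau_0}f(\tau)\,\tau^i\,d\tau=0\qquad\text{for }0\le i\le k-2.
\]
In particular, every pole of $f$ of order less than $k$ in the upper half plane is a CM point. Moreover, there is a meromorphic modular form $h$ of weight $2-k$ such that $f-(q\,d/dq)^{k-1}h$ has poles only at CM points and cusps.
\item For every $\gamma\in\mathrm{GL}_2^+(\QQ)$, the form $f|_k\gamma$ is magnetic of depth $d$.
\end{enumerate}
\end{theorem}

The link between the coefficients of $f$ and the Frobenius of the curve at a pole was studied by Zhang \cite{Zhang} and by Allen, Long and Saad \cite{ALS}. We prove the form of it that we need. We do not address the conjecture of \cite{BDM} on the algebraicity of residues, and our method gives no algebraic independence.

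The paper is arranged as follows. In \S\ref{S:Ram} we recall the Ramanujan vector field, prove a zero estimate, and bound the coordinates of isogenous curves. In \S\ref{S:disc} we study the isogenous curves that share a residue disc and obtain the $p$-adic estimate, Proposition \ref{prop:padic}. Theorem \ref{thm:main} and Corollary \ref{cor:E2} are proved in \S\ref{S:proof}. Theorems \ref{thm:gamma} and \ref{thm:magnetic} are derived in \S\ref{S:gamma} and \S\ref{S:mag}.

\section{The Ramanujan vector field}\label{S:Ram}

\subsection{Coordinates}
Let $E$ be an elliptic curve over a $\QQ$-algebra, $\omega$ a generator of its invariant differentials, and $\Lambda$ a complement of $\omega$ in $\dR(E)$. There are unique $P,Q,R$ such that
\[
E:\ y^2=4x^3-\frac{Q}{12}\,x+\frac{R}{216},\qquad \omega=\frac{dx}{y},\qquad \Lambda\text{ is spanned by }\eta=\Big(x-\frac P{12}\Big)\omega .
\]
We write $\bz(E,\omega,\Lambda)=(P,Q,R)$ and give $P,Q,R$ the weights $2,4,6$. Replacing $\omega$ by $\omega/c$ replaces $\bz$ by $c\cdot\bz:=(c^2P,c^4Q,c^6R)$. For any absolute value put
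\[
\|\bz\|=\max(|P|^{1/2},|Q|^{1/4},|R|^{1/6}).
\]
For an ordinary curve, $E_2(E,\omega)$ is the coordinate $P$ of the unit root line.

Let $\nabla$ be the Gauss--Manin connection, and let $\langle\ ,\ \rangle$ be the cup product, normalized by $\langle\omega,x\omega\rangle=1$. The derivation
\[
D=\frac{P^2-Q}{12}\frac{\partial}{\partial P}+\frac{PQ-R}{3}\frac{\partial}{\partial Q}+\frac{PR-Q^2}{2}\frac{\partial}{\partial R}
\]
raises weights by $2$. On the open set $Q^3\ne R^2$, a tangent vector $v$ is determined by $\nabla_v\omega$ and $\nabla_v\eta$, and one has $\nabla_D\omega=\eta$ and $\nabla_D\eta=0$; see \cite[Appendix 1]{Katz73} and \cite{Mov}.

Consider a one-parameter family in which $\Lambda$ is spanned by a horizontal section $\eta$ with $\langle\omega,\eta\rangle=1$. Then $\nabla\omega=\eta\otimes\langle\omega,\nabla\omega\rangle$. Hence, for every polynomial $F$,
\begin{equation}\label{eq:ode}
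d\big(F(\bz)\big)=(DF)(\bz)\,\langle\omega,\nabla\omega\rangle .
\end{equation}

\subsection{A zero estimate}
For a point $\bz$, put
\[
\ord_{\bz}F=\min\{m\ge0 : (D^mF)(\bz)\ne0\}.
\]
By the Leibniz rule this is additive on products. For homogeneous $F$ it is unchanged when $\bz$ is replaced by $c\cdot \bz$. The next lemma is an elementary case of the multiplicity estimates of Nesterenko \cite{Nest}.

\begin{lemma}\label{lem:zero}
Let $F\in\CC[P,Q,R]$ be nonzero and homogeneous of weight $w$, and let $\bz\in\CC^3$ satisfy $Q^3\neq R^2$. Then $\ord_\bz F\le w^2$.
\end{lemma}

\begin{proof}
First let $F\in\CC[Q,R]$. The curve attached to $\bz$ is a fiber $\tau=\tau_0$ of the family $\CC/(\ZZ+\tau\ZZ)$. Extend its line $\Lambda$ horizontally. Since $\langle\omega,\nabla\omega\rangle$ does not vanish, \eqref{eq:ode} shows that $\ord_\bz F$ is the order at $\tau_0$ of the modular form $F(E_4,E_6)$. By the valence formula it is at most $w/4$.

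By additivity it remains to treat an irreducible $F$ which involves $P$. Suppose $F$ divides $DF$. Comparing weights gives $DF=cPF$ with $c\in\CC$. Substitute the algebraically independent series $E_2,E_4,E_6$, on which $D$ acts as $q\,d/dq$. Then $c$ is the order of $F$ at $q=0$, and $F$ is a constant multiple of $(Q^3-R^2)^c$. This is a contradiction.

So the resultant $G$ of $F$ and $DF$ with respect to $P$ is a nonzero homogeneous element of $\CC[Q,R]$. Its weight is at most $w(w+2)$, and it lies in the ideal $(F,DF)$. Therefore
\[
\ord_\bz F\le 1+\ord_\bz G\le 1+w(w+2)/4\le w^2. \qedhere
\]
\end{proof}

\subsection{Isogenies}
Let $\bz=\bz(E,\omega,\Lambda)$, and let $\varphi:E\to E/H$ be the quotient by a subgroup of odd order $n$. Let $\omega_H$ and $\Lambda_H$ be the differential and the line on $E/H$ which pull back to $\omega$ and $\Lambda$. Put $\bz_H=\bz(E/H,\omega_H,\Lambda_H)$.

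By V\'elu \cite{Velu}, $x(\varphi(\,\cdot\,))=x+\sum_h\big(x(\,\cdot+h)-x(h)\big)$, where $h$ runs over $H\setminus\{0\}$. Translations act trivially on cohomology. With $X_h=12\,x(h)$, it follows that $\bz_H$ has the coordinates
\begin{equation}\label{eq:velu}
nP-\sum_hX_h,\qquad Q+5\sum_h(X_h^2-Q),\qquad R-\frac72\sum_h(5X_h^3-9QX_h+4R).
\end{equation}
Since $X_h=X_{-h}$, the factor $7/2$ introduces no denominator.

\begin{lemma}\label{lem:size}
\begin{enumerate}
\item Over $\CC_p$, if $p\nmid n$, then $\|\bz_H\|\le\|\bz\|$.
\item Suppose the coordinates of $\bz$ are algebraic integers. Then so are those of $n\cdot\bz_H$. Every complex conjugate of $\bz_H$ has norm at most $c\,n^{3/2}$, where $c$ depends only on $\bz$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $X_h$ is a root of the $n$th division polynomial of $Y^2=X^3-3QX+2R$. This polynomial lies in $\ZZ[Q,R][X]$ and has leading coefficient $n$. So $nX_h$ is integral over $\ZZ[Q,R]$. This proves the integrality in (2), and it proves (1) after scaling to $\|\bz\|=1$.

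Over $\CC$, a nonzero $n$-torsion point is at distance $\gg1/n$ from the period lattice, so $|X_h|\ll n^2$. Apply this to the finitely many conjugates of $\bz$ and use \eqref{eq:velu}.
\end{proof}

\section{Isogenous curves in a residue disc}\label{S:disc}

In this section and in \S\S\ref{ss:aux}--\ref{ss:end} we assume that condition (1) of Theorem \ref{thm:main} holds and that condition (2) fails. Choose a number field $K$ over which $E$ and the given eigenline $\Lambda$ are defined, and over which $E$ has good reduction at our place. Let $O\subset\CC_p$ be the ring of integers of $K\cdot W[1/p]$, and let $\varpi$ be a uniformizer. In this section $|\cdot|$ is the absolute value of $\CC_p$.

\subsection{The deformation disc}\label{ss:def}
Let $\cE$ over $W[[t]]$ be the universal deformation of $\bar E$, and let $\omega(t)$ generate its invariant differentials. We have $E=\cE_{t_0}$ for some $t_0\in\varpi O$. We use three standard facts; see \cite{KatzDwork} and \cite[\S2]{BO}.
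\begin{itemize}
\item[(a)] The Kodaira--Spencer map is an isomorphism. That is, $\langle\omega,\nabla\omega\rangle=\kappa(t)\,dt$ with $\kappa\in W[[t]]^\times$.
\item[(b)] Each $\xi\in H^1_{\mathrm{cris}}(\bar E/W)\otimes\CC_p$ extends to a horizontal section $\xi(t)$ which converges on $|t|<1$. Evaluation at $t_0$ is the isomorphism \eqref{eq:BO}.
\item[(c)] If $t,t'\in\varpi O$ and $\varphi:\cE_t\to\cE_{t'}$ lifts $\gamma\in\mathrm{End}(\bar E)$, then $\varphi^*(\xi(t'))=(\gamma^*\xi)(t)$.
\end{itemize}
Let $\eta(t)$ be a horizontal section such that $\eta(t_0)$ spans $\Lambda$. Put $u(t)=\langle\omega(t),\eta(t)\rangle$. This is an analytic function on $|t|<1$.

A subgroup of $\bar E$ of order prime to $p$ lifts uniquely to $\cE$, and we use the same letter for the lift. Let $\gamma\in\ZZ[\alpha]$ have degree prime to $p$. Then $\gamma$ identifies the special fiber of $E/\ker\gamma$ with $\bar E$. We obtain a point $t_\gamma\in\varpi O$ and an isogeny
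\[
\varphi_\gamma:E\longrightarrow\cE_{t_\gamma}
\]
which lifts $\gamma$. This isogeny is \'etale, and the eigenvalues of $\gamma^*$ are $p$-adic units. By (c),
\begin{equation}\label{eq:pull}
\varphi_\gamma^*\,\omega(t_\gamma)=\varepsilon_\gamma\,\omega(t_0),\qquad \varphi_\gamma^*\,\eta(t_\gamma)=\varepsilon'_\gamma\,\eta(t_0),\qquad|\varepsilon_\gamma|=|\varepsilon'_\gamma|=1.
\end{equation}
The second equation is the only place where we use that $\Lambda$ is an eigenline.

\begin{lemma}\label{lem:points}
\begin{enumerate}
\item If $t_\gamma=t_{\gamma'}$, then $\gamma/\gamma'\in\QQ$.
\item We have $|u(t_\gamma)|=|u(t_0)|\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $t_\gamma=t_{\gamma'}$, then $\varphi_\gamma$ followed by the dual of $\varphi_{\gamma'}$ is an endomorphism of $E$. It lifts $\overline{\gamma'}\gamma=a+b\alpha$, where $a,b\in\ZZ$. So $b\alpha$ lifts, and $b=0$ by assumption. This proves (1).

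By \eqref{eq:pull}, $\deg(\gamma)\,u(t_\gamma)=\varepsilon_\gamma\varepsilon_\gamma'\,u(t_0)$. Suppose $u(t_0)=0$. By (1), the elements $\gamma=1+p^i\alpha$ with $i\ge1$ then give infinitely many zeros of $u$ in the closed disc $|t|\le|\varpi|$. Hence $u=0$, and $\eta=g\omega$ for a nonzero function $g$. But then $0=\langle\omega,\nabla\eta\rangle=g\kappa\,dt$, contrary to (a).
\end{proof}

Thus $\Lambda$ is a complement of the invariant differentials. Choose a differential $\omega_E$ over $K$ such that the coordinates of
\[
\ba:=\bz(E,\omega_E,\Lambda)
\]
are integers of $K$.

\subsection{An equivalence relation on subgroups}\label{ss:equiv}
Call a prime $\ell$ \emph{admissible} if it does not divide $2p\cdot\mathrm{disc}\,\ZZ[\alpha]$ and $\ell=\lambda_\ell\bar\lambda_\ell$ for some $\lambda_\ell\in\ZZ[\alpha]$. Up to finitely many exceptions, these are the primes which split completely in the ring class field of $\ZZ[\alpha]$. So they have positive natural density. For such $\ell$, the kernels of $\lambda_\ell$ and $\bar\lambda_\ell$ are two distinct subgroups of order $\ell$, stable under $\ZZ[\alpha]$.

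Let $\cS$ be a finite set of admissible primes and put $L=\prod_{\ell\in\cS}\ell$. Identify $E[L]$ with $\bar E[L]$ by reduction. Let $\Sigma$ be the set of subgroups $H=\bigoplus_\ell H_\ell$ of $E$ whose order divides $L$. It has $\prod(\ell+2)\le L^2$ elements.

For $H\in\Sigma$, let $I_H$ be the set of $\ell\in\cS$ such that $H_\ell$ is the kernel of an element $\gamma_\ell\in\{1,\lambda_\ell,\bar\lambda_\ell\}$. Put
\[
\gamma_H=\prod_{\ell\in I_H}\gamma_\ell,\qquad C_H=\gamma_H(H)\subset\bar E .
\]
Then $H=\gamma_H^{-1}(C_H)$, and $C_H$ has order $\prod_{\ell\notin I_H}\ell$. We write $H\sim H'$ when $C_H=C_{H'}$.

For $I\subset\cS$, let $\Pi_I$ be the set of the $3^{\#I}$ products $\prod_{\ell\in I}\gamma_\ell$ with $\gamma_\ell\in\{1,\lambda_\ell,\bar\lambda_\ell\}$. No two of them have a rational quotient, since a rational number has the same valuation at $\lambda_\ell$ and at $\bar\lambda_\ell$. For $\ell\notin I$, an element of $\Pi_I$ acts bijectively on $\bar E[\ell]$ and preserves $\ker\lambda_\ell$ and $\ker\bar\lambda_\ell$. Hence the equivalence classes are exactly the sets
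\begin{equation}\label{eq:class}
\{\gamma^{-1}(C):\gamma\in\Pi_I\}.
\end{equation}
Here $I\subset\cS$ is arbitrary, and $C=\bigoplus_{\ell\notin I}C_\ell$, where $C_\ell$ is one of the $\ell-1$ other subgroups of order $\ell$.

\begin{lemma}\label{lem:gal}
Put $e_H=(\#H)^{-1/2}$. Summing over ordered pairs, we have
\[
\sum_{H\sim H'}e_He_{H'}\ \ge\ \prod_{\ell\in\cS}\Big(1+\frac2{\sqrt\ell}\Big)\cdot\sum_{H\in\Sigma}e_H^2 .
\]
\end{lemma}

\begin{proof}
The sum of $e_H$ over the class \eqref{eq:class} is $\prod_{\ell\in I}(1+2/\sqrt\ell)\prod_{\ell\notin I}\ell^{-1/2}$. So the left-hand side equals
\[
\prod_{\ell\in\cS}\Big(\Big(1+\frac2{\sqrt\ell}\Big)^2+\frac{\ell-1}\ell\Big)=\prod_{\ell\in\cS}\Big(2+\frac4{\sqrt\ell}+\frac3\ell\Big).
\]
Also $\sum e_H^2=\prod(2+1/\ell)$. The lemma follows by comparing the factors.
\end{proof}

\subsection{The $p$-adic estimate}
From now on $c_1,c_2,\dots$ denote positive constants which depend on the data fixed in \S\ref{ss:def}, but not on $\cS$ or on the polynomial $F$ below.

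\begin{prop}\label{prop:padic}
Let $F\in\ZZ[P,Q,R]$ be nonzero and homogeneous of weight $w$. For $H\in\Sigma$ put
\[
T_H=\ord_{\ba_H}F,\qquad S_H=\sum_{H'\sim H}T_{H'} .
\]
Then $\log|(D^{T_H}F)(\ba_H)|\le c_1(w+T_H)-c_2S_H$.
\end{prop}

\begin{proof}
Let $Q(t),R(t)$ be the coordinates of $(\cE,\omega)$. Write $\eta=(ux-v/12)\,\omega$, with $v$ analytic on $|t|<1$. Where $u\ne0$, the triple $(\cE_t,\,\omega/u,\,\CC_p\eta)$ has the coordinates
\[
\bz(t)=(uv,\ u^4Q,\ u^6R).
\]
These functions are analytic on the whole disc $|t|<1$. Put $r=|\varpi|^{1/2}$. Choose $B\ge1$ such that $\|\bz(t)\|\le B$ and $|u(t)|\le B$ for $|t|\le r$.

Let the class of $H$ be \eqref{eq:class}, and let $n=\#C$. By \eqref{eq:velu}, the coordinates $\bz_C(t)$ of the quotient family $\cE/C$ are analytic on $|t|<1$. By Lemma \ref{lem:size}(1) and continuity, $\|\bz_C(t)\|\le B$ for $|t|\le r$. So the function
\[
f(t)=F(\bz_C(t))
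\]
is bounded by $B^w$ on $|t|\le r$. An isogeny of degree $n$ multiplies the cup product by $n$. Therefore \eqref{eq:ode}, applied to $\cE/C$, gives
\begin{equation}\label{eq:flow}
(D^mF)(\bz_C(t))=\Big(\frac{n\,u^2}{\kappa}\,\frac d{dt}\Big)^mf(t)\qquad(m\ge0).
\end{equation}

Let $\gamma\in\Pi_I$. The composite $E\to\cE_{t_\gamma}\to\cE_{t_\gamma}/C$ has kernel $\gamma^{-1}(C)$. By \eqref{eq:pull} it pulls the chosen line back to $\Lambda$, and the chosen differential back to $\varepsilon_\gamma\,\omega(t_0)/u(t_\gamma)$. With Lemma \ref{lem:points}(2), this gives
\begin{equation}\label{eq:scale}
\bz_C(t_\gamma)=\mu_\gamma\cdot\ba_{\gamma^{-1}(C)},
\end{equation}
where $|\mu_\gamma|$ is a nonzero constant independent of $\gamma$ and $C$. Since $u(t_\gamma)\ne0$, equations \eqref{eq:flow} and \eqref{eq:scale} show that $f$ vanishes at $t_\gamma$ to order exactly $T_{\gamma^{-1}(C)}$.

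The points $t_\gamma$ for $\gamma\in\Pi_I$ are distinct by Lemma \ref{lem:points}(1), and $|t_\gamma|\le r^2$. The supremum norm on $|t|\le r$ is multiplicative. Hence
\[
f(t)=f_1(t)\prod_{\gamma\in\Pi_I}(t-t_\gamma)^{T_{\gamma^{-1}(C)}},\qquad\text{with } |f_1(t)|\le B^wr^{-S_H}\text{ for }|t|\le r .
\]
Put $m=T_H$. The coefficient of $(t-t_{\gamma_H})^m$ in $f$ has absolute value at most
\[
B^wr^{-S_H}\,r^{2(S_H-m)}=B^w\,r^{S_H-2m}.
\]
By \eqref{eq:flow}, $(D^mF)(\bz_C(t_{\gamma_H}))$ is this coefficient times $m!$ times the value of $(nu^2/\kappa)^m$ at $t_{\gamma_H}$. Its absolute value is thus at most $B^{w+2m}r^{S_H-2m}$. By \eqref{eq:scale} it equals $\mu_{\gamma_H}^{w+2m}(D^mF)(\ba_H)$. The proposition follows with $c_2=-\log r$.
\end{proof}

\section{Proof of the transcendence theorem}\label{S:proof}

Let $\cS$ be the set of all admissible primes up to a large number $Y$. By Lemma \ref{lem:size}(2), the points $L\cdot\ba_H$ for $H\in\Sigma$ have integral coordinates, and all their complex conjugates have norm at most $L^3$.

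\subsection{The auxiliary form}\label{ss:aux}
The derivation $12D$ preserves $\ZZ[P,Q,R]$. Let $|F|_1$ be the sum of the absolute values of the coefficients of $F$. If $F$ has weight $w$, then $|12DF|_1\le2w|F|_1$. So for $F\in\ZZ[P,Q,R]$ of weight $w$, the number
\[
\beta(F,H,m)=\big((12D)^mF\big)(L\cdot\ba_H)
\]
is an algebraic integer, and all its complex conjugates have absolute value at most
\begin{equation}\label{eq:house}
(2w+4m)^m\,L^{3(w+2m)}\,|F|_1 .
\end{equation}
We take $w=576\,[K:\QQ]\,\#\Sigma$. Then $\log w\le c_3\log L$.

\begin{lemma}\label{lem:siegel}
There is a nonzero $F\in\ZZ[P,Q,R]$, homogeneous of weight $w$, such that
\[
\log|F|_1\le c_4\,w\log L\qquad\text{and}\qquad w\le T_H\le w^2\quad\text{for all }H\in\Sigma .
\]
\end{lemma}

\begin{proof}
Let $\nu$ be the number of monomials of weight $w$. Then $(w/12)^2\le \nu\le w^2$. Extend each complex embedding of $K$ to an embedding $\sigma$ of $\Qb$. Consider the linear forms $F\mapsto\sigma\beta(F,H,m)$ for these $\sigma$, all $H\in\Sigma$, and $0\le m<w$. There are $\mu=[K:\QQ]\,\#\Sigma\cdot w$ of them, so $\nu\ge4\mu$.

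By \eqref{eq:house}, each form is bounded by $A=w^2(6w)^wL^{9w}$ times the largest absolute value of a coefficient of $F$. There are $(4A+1)^\nu$ polynomials with integer coefficients in $[0,4A]$. Divide the ranges of the real and imaginary parts of the forms into intervals of length $1/2$. This gives at most $(16A^2+1)^{2\mu}<(4A+1)^{\nu}$ boxes.

Let $F$ be the difference of two distinct polynomials in the same box. Since $\Sigma$ is stable under $\Gal(\Qb/K)$, every conjugate of $\beta(F,H,m)$ with $m<w$ is a value of one of our forms. So all these conjugates have absolute value less than $1$, and the algebraic integers $\beta(F,H,m)$ vanish. Thus $T_H\ge w$. The upper bound for $T_H$ is Lemma \ref{lem:zero}.
\end{proof}

\subsection{The product formula}\label{ss:end}
Fix $F$ as in Lemma \ref{lem:siegel}, and put $\beta_H=\beta(F,H,T_H)\ne0$. The group $G=\Gal(K(E[L])/K)$ acts on $\Sigma$. By \eqref{eq:velu} we have $\sigma\ba_H=\ba_{\sigma H}$ for $\sigma\in G$. Hence
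\[
T_{\sigma H}=T_H,\qquad\sigma\beta_H=\beta_{\sigma H}.
\]
The relation $\sim$ need not be preserved by $G$.

By \eqref{eq:house} and Lemma \ref{lem:siegel}, every complex conjugate of $\beta_H$ is at most $\exp(c_5T_H\log L)$ in absolute value. The product $b=\prod_{\sigma\in G}\beta_{\sigma H}$ is a nonzero integer of $K$, so
\[
|b|_p\ge|N_{K/\QQ}\,b|_p\ge|N_{K/\QQ}\,b|_\infty^{-1}.
\]
It follows that
\[
\frac1{\#G}\sum_{\sigma\in G}\log|\beta_{\sigma H}|_p\ \ge\ -[K:\QQ]\,c_5\,T_H\log L .
\]
On the other hand, Proposition \ref{prop:padic} gives $\log|\beta_{\sigma H}|_p\le2c_1T_H-c_2S_{\sigma H}$. Combining the two bounds, we get
\begin{equation}\label{eq:key}
\frac1{\#G}\sum_{\sigma\in G}S_{\sigma H}\ \le\ c_6\,T_H\log L\qquad\text{for all }H\in\Sigma .
\end{equation}

We now eliminate the unknown orders $T_H$ by Schur's test. We have
\[
2e_He_{H'}\le e_H^2\frac{T_{H'}}{T_H}+e_{H'}^2\frac{T_H}{T_{H'}} .
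\]
The function $H\mapsto e_H^2/T_H$ is $G$-invariant. Hence \eqref{eq:key} gives
\[
\sum_{H\sim H'}e_He_{H'}\le\sum_{H}\frac{e_H^2}{T_H}\,S_H=\sum_H\frac{e_H^2}{T_H}\cdot\frac1{\#G}\sum_{\sigma\in G}S_{\sigma H}\le c_6\log L\sum_He_H^2 .
\]
By Lemma \ref{lem:gal},
\[
\prod_{\ell\in\cS}\Big(1+\frac2{\sqrt\ell}\Big)\le c_6\log L\le c_6\,Y\log Y .
\]
But $\#\cS\ge c_7Y/\log Y$, so the left-hand side is at least $\exp(c_7\sqrt Y/\log Y)$. This is impossible for large $Y$. Thus (1) implies (2) in Theorem \ref{thm:main}.

Conversely, if a nonzero multiple of $\alpha$ lifts, then $\alpha^*$ preserves $\dR(E/\Qb)$, and both eigenlines are defined over $\Qb$. This completes the proof of Theorem \ref{thm:main}. \qed

\subsection{Proof of Corollary \ref{cor:E2}}
For (1), let $\pi$ be the Frobenius endomorphism of a model of $\bar E$ over a finite field. It generates the quadratic field $\mathrm{End}(\bar E)\otimes\QQ$. So a nonzero multiple of $\pi$ lifts exactly when $E$ has CM, and then both eigenlines of $\pi^*$ are defined over $\Qb$. The unit root line is one of these eigenlines, and it is defined over $\Qb$ exactly when $E_2(E,\omega)$ is algebraic. Now apply Theorem \ref{thm:main}.

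For (2), the Frobenius $\pi$ has degree $p$, so $\pi\notin\ZZ$. Suppose its matrix is algebraic. By Theorem \ref{thm:main} a nonzero multiple of $\pi$ lifts, so $E$ has CM. Moreover $\pi^*$ preserves the line of invariant differentials, which is defined over $\QQ_p$. Hence $X^2-a_pX+p$ has a root in $\QQ_p$, and so $p\nmid a_p$. \qed

\section{Values of the $p$-adic Gamma function}\label{S:gamma}

We prove Theorem \ref{thm:gamma}. The Frobenius matrices of Fermat curves are known in terms of $\Gamma_p$; see Katz \cite{Katz81} and Coleman \cite{Coleman}. We include the short computation in our two cases, by Katz's method.

Let $E$ be the curve $y^2=1-x^4$ if $N=4$, and $y^3=1-x^3$ if $N=3$, with origin $(0,1)$. It has good reduction at $p$. Put $b=2/N$ and
\[
\omega=(1-x^N)^{-b}\,dx=\sum_nA_nx^n\frac{dx}x,\qquad \eta=x^{N-2}(1-x^N)^{b-1}\,dx=\sum_nB_nx^n\frac{dx}x .
\]
The nonzero coefficients are $A_{Ni+1}=(b)_i/i!$ and $B_{Nj+N-1}=(1-b)_j/j!$.

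The form $\omega$ is holomorphic. The form $\eta$ has double poles at infinity and no residues. For a primitive $N$th root of unity $\zeta$, the automorphism $[\zeta]:x\mapsto\zeta x$ multiplies $\omega$ by $\zeta$ and $\eta$ by $\zeta^{-1}$. A function with at most simple poles at infinity, and no other poles, is a combination of $1,x,y$. The character $\zeta^{-1}$ does not occur in that span, so $\eta$ is not exact. Hence $\omega,\eta$ is a basis of $\dR(E/\QQ)$.

As $p\equiv-1\bmod N$, the Frobenius satisfies $\pi[\zeta]=[\zeta^{-1}]\pi$. So $\pi^*$ exchanges the two eigenlines of $[\zeta]$. It has trace $0$, the reduction is supersingular, and
\[
\pi^*\omega=c\,\eta,\qquad\pi^*\eta=-(p/c)\,\omega
\]
for some $c\in\QQ_p^\times$. By Corollary \ref{cor:E2}(2), $c$ is transcendental. Since $\Gamma_p(1/2)^2=\pm1$ for odd $p$, Theorem \ref{thm:gamma} follows from the next lemma.

\begin{lemma}
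We have $c=\pm\dfrac pN\,\Gamma_p(1-b)\,\Gamma_p(1/N)^2$.
\end{lemma}

\begin{proof}
Expansion at the origin maps $\dR(E/\ZZ_p)$ to $\ZZ_p[[x]]\,dx/d\ZZ_p[[x]]$ and carries $\pi^*$ to the substitution $x\mapsto x^p$ \cite{Katz81}. Therefore $|pA_n-cB_{pn}|\le C|n|$ for a constant $C$.

Take $n=p^{2s}$. The series $\sum A_nx^n/n$ is the logarithm of a formal group of height two over $\ZZ_p$. Its Newton polygon has the vertices $(p^{2s},-s)$, so $|A_n|=|p|^s$. It follows that
\begin{equation}\label{eq:limit}
p/c=\lim_{s\to\infty}B_{p^{2s+1}}/A_{p^{2s}} .
\end{equation}

The corresponding indices are $i=(p^{2s}-1)/N$ and $j=pi+(p+1)/N-1$. The factors of $j!$ divisible by $p$ have product $p^i\,i!$. The factors of $(1-b)_j$ divisible by $p$ are $p(b+l)$ for $0\le l<i$, and they have product $p^i(b)_i$. By the definition of $\Gamma_p$,
\[
\frac{B_{p^{2s+1}}}{A_{p^{2s}}}=-\frac{\Gamma_p(1-b+j)}{\Gamma_p(1-b)\,\Gamma_p(j+1)}\ \longrightarrow\ -\frac{\Gamma_p(-1/N)}{\Gamma_p(1-b)\,\Gamma_p(1/N)},
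\]
because $j\to1/N-1$ in $\ZZ_p$. Finally, $\Gamma_p(-1/N)=N\,\Gamma_p(1-1/N)=\pm N/\Gamma_p(1/N)$. Substitute this in \eqref{eq:limit}.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} applies to any CM curve with supersingular reduction, with $\alpha$ any endomorphism of $\bar E$ outside the CM field. The periods of such curves are the subject of the $p$-adic Chowla--Selberg formula of Ogus \cite{Ogus}.
\end{remark}

\section{Magnetic modular forms}\label{S:mag}

We prove Theorem \ref{thm:magnetic}. We may assume $N\ge3$. Since $f$ has algebraic coefficients, it is defined over a number field. So we can write
\[
f=g/G,\qquad G=\Delta^a\,\Phi(j),
\]
where $\Phi\in\QQ[X]$ is monic and $g,G$ are holomorphic modular forms.

Take a prime $p\nmid 6NM$ and any embedding $\Qb\subset\CC_p$. For all large $p$, independently of the embedding, the coefficients of $g$ are integral, the roots of $X(X-1728)\Phi(X)$ are integral, and distinct roots have distinct reductions. We consider only such $p$. Let $O$ be the ring of integers of a sufficiently large finite extension of $W[1/p]$.

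\subsection{A congruence on the Igusa tower}
Let $\VV$ be Katz's ring of generalized $p$-adic modular functions of level $\Gamma(N)$ over $O$. Its elements are functions of an elliptic curve over a $p$-adic $O$-algebra, a level $N$ structure with fixed Weil pairing, and an isomorphism of the formal group with $\widehat{\mathbf G}_m$. This isomorphism gives a canonical differential $\omega_{\mathrm{can}}$. We use the following facts from \cite[Chapter V]{Katz76}.
\begin{itemize}
\item[(i)] A holomorphic modular form with coefficients in $O$ gives an element of $\VV$, by evaluation on $\omega_{\mathrm{can}}$.
\item[(ii)] An element of $\VV[1/p]$ lies in $\VV$ if and only if its $q$-expansion has coefficients in $O$.
\item[(iii)] There is a derivation $\theta$ of $\VV$ which acts on $q$-expansions as $q\,d/dq$. It is dual to $\langle\omega_{\mathrm{can}},\nabla\omega_{\mathrm{can}}\rangle$. The section $\eta_{\mathrm{can}}=\nabla_\theta\,\omega_{\mathrm{can}}$ is horizontal and spans the unit root line.
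\end{itemize}
The group $\mathrm{SL}_2(\ZZ/N)$ acts on $\VV$ through the level structure, and this action commutes with $\theta$.

Let $s\ge1$. Truncate the Mahler expansion of the characteristic function of $p^s\ZZ_p$. We obtain $\Psi_s\in\QQ[X]$ with $\Psi_s(0)=1$ whose values on $\ZZ_p$ are congruent to this function modulo $p^{sd}$. For large $m$ we have
\begin{equation}\label{eq:Psi}
\Psi_s(\theta)f=h_s/G^m\qquad\text{with }h_s\in\VV[1/p].
\end{equation}
The left-hand side has the expansion $\sum\Psi_s(n/N)\,a_nq^{n/N}$. If $p^s\mid n$, then $p^{sd}$ divides $a_n$. Otherwise $p^{sd}$ divides $\Psi_s(n/N)$. By (ii),
\begin{equation}\label{eq:div}
h_s\in p^{sd}\,\VV .
\end{equation}

\subsection{Stability}
Let $\gamma\in\mathrm{SL}_2(\ZZ)$ and write $f|_k\gamma=\sum a_n'q^{n/N}$. The form $G$ has level one and is a unit in $O((q))$. So $a'_n\in O$. Applying $\gamma$ to \eqref{eq:Psi} and \eqref{eq:div}, we find that $p^{sd}$ divides $\Psi_s(n/N)\,a_n'$. When $p^s\mid n$ the first factor is a unit. Hence $a_n'\in n^dO$ for all $n$.

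This holds for all large $p$ and all embeddings, so $f|_k\gamma$ is magnetic of depth $d$. For upper triangular $\gamma\in\mathrm{GL}_2^+(\QQ)$ the same is clear from the Fourier expansion. These two kinds of matrices generate $\mathrm{GL}_2^+(\QQ)$, which proves part (2).

\subsection{Poles}
Let $\tau_0$ be a pole of $f$ which is not a CM point. It gives a point $y\in Y(N)(\Qb)$ and an elliptic curve $E/\Qb$ without CM. Each $\xi\in\dR(E/\Qb)$ extends to a horizontal section on the formal neighborhood of $y$. Define
\[
\rho(\xi)=\Res_y\ f(\cE,\omega)\,\langle\omega,\xi\rangle^{k-2}\,\langle\omega,\nabla\omega\rangle ,
\]
where $\cE$ is the universal curve and $\omega$ is a local generator of its invariant differentials. This does not depend on $\omega$. It is a binary form of degree $k-2$ defined over $\Qb$, and its formation commutes with extension of scalars.

Over $\CC$, take $\omega=dz$ on $\CC/(\ZZ+\tau\ZZ)$. Then $\langle\omega,\nabla\omega\rangle$ is a nonzero constant times $d\tau$, and $\langle\omega,\xi\rangle$ runs through all polynomials in $\tau$ of degree at most one. So the residues in Theorem \ref{thm:magnetic}(1) vanish if and only if $\rho=0$.

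The curve $E$ has infinitely many places of good ordinary reduction \cite[Chapter IV]{Serre}. Choose $p$ and the embedding to give such a place. The universal deformation of $\bar E$ over $O[[t]]$ carries the level structure of $y$, and its formal group is isomorphic to $\widehat{\mathbf G}_m$. This gives a homomorphism $\VV\to O[[t]]$. Write $\langle\omega_{\mathrm{can}},\nabla\omega_{\mathrm{can}}\rangle=\kappa\,dt$, so that $\theta$ becomes $\kappa^{-1}d/dt$. Let $t_0$ be the parameter of $E$.

Since $\langle\omega_{\mathrm{can}},\eta_{\mathrm{can}}\rangle=1$, we have
\[
\rho(\eta_{\mathrm{can}})=\Res_{t_0}f\,\kappa\,dt=\Res_{t_0}\big(\Psi_s(\theta)f\big)\,\kappa\,dt=\Res_{t_0}\frac{h_s\,\kappa\,dt}{G^m}.
\]
The second equality holds because $\Psi_s(0)=1$ and each $(\theta\phi)\,\kappa\,dt=d\phi$ is exact.

By the choice of $p$, the reduction of $j(E)$ differs from those of $0$, $1728$ and the other roots of $\Phi$. So $j$ is a coordinate on the disc, and $G$ is a power of $t-t_0$ times a unit of $O[[t]]=O[[t-t_0]]$. By \eqref{eq:div}, the last residue lies in $p^{sd}O$. This holds for all $s$, so $\rho$ vanishes on the unit root line of $E$.

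By Corollary \ref{cor:E2}(1), this line is not defined over $\Qb$. A nonzero binary form over $\Qb$ cannot vanish on it. Hence $\rho=0$.

Thus, at each pole $\tau_0$ which is not a CM point, the Laurent series of $f$ has no term $(\tau-\tau_0)^{-i}$ with $1\le i\le k-1$. So the pole has order at least $k$, and $f$ is locally $(q\,d/dq)^{k-1}$ of a meromorphic function. There are finitely many such poles on the affine curve $Y(N)$. Choose a meromorphic modular form $h$ of weight $2-k$ with the principal parts of these local primitives and no other poles on $Y(N)$. By Bol's identity, $(q\,d/dq)^{k-1}h$ is modular of weight $k$. The difference $f-(q\,d/dq)^{k-1}h$ has poles only at CM points and cusps. This completes the proof of Theorem \ref{thm:magnetic}. \qed

\end{document}
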